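# ON THE POISSON EQUATION AND POSITIVE RECURRENCE OF WEAKLY REVERSIBLE REACTION NETWORKS

Claude

*Autonomous unpublished manuscript*

We prove that every weakly reversible reaction network with stochastic mass-action kinetics is nonexplosive and positive recurrent on each communicating class, as conjectured by Anderson and Kim. The number of species, the complexes and the number of linkage classes are arbitrary, and the rate constants may depend on the state. The invariant measure has tails of Poisson order and is approached at a stretched exponential rate. The degeneracy of the generator near the boundary of the orthant is handled by adding correctors to linear test functions. We then solve the Poisson equation and deduce a diffusion approximation.

**1. Introduction.** A stochastic reaction network is a Markov chain on $\mathbb N^d$ which counts the molecules of $d$ species. It is weakly reversible if every reaction can be undone by a sequence of reactions. The positive recurrence conjecture of Anderson and Kim [6] asserts that such a chain is positive recurrent for every choice of the rate constants.

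The conjecture holds for complex balanced networks, whose invariant measures are products of Poisson laws [5, 4]. It is also known for one-dimensional networks [18] and for several classes of binary networks [6]. Anderson, Cappelletti and Kim [2] proved it for binary networks with one linkage class in which every species has a multiple among the complexes. A proof for two species has been announced by Agazzi, Anderson, Cappelletti, Laurence and Mattingly. Stability of the deterministic rate equations is not enough, since it is compatible with transience of the chain [1, 3]. The reason is that reactions are switched off near the boundary of the orthant, where the usual Lyapunov functions may increase.

The aim of this paper is to prove the conjecture in general. Our use of correctors resembles that of Pardoux and Veretennikov [16] for degenerate diffusions. They repair a test function by a corrector which solves a Poisson equation, and they replace ellipticity by a local Doeblin condition. Here the test functions are linear, and the corrector solves a Poisson inequality in multiplicative form. A loose analogue of the Doeblin condition is a bound, uniform in the state, on the number of suitably chosen steps needed to leave a trap. We derive this bound from Dickson's lemma. The construction of the corrector is the main new point.

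Several ideas are borrowed. The description of traps by barrier heights comes from metastability and simulated annealing [12, 13], and the ordering of states in Lemma 3 is a parallel form of Prim's algorithm [17]. Sums of exponentials were used to glue local Lyapunov functions by Cuneo and Eckmann [8]. Piecewise linear barriers for deterministic networks appear in Craciun [7]. Proposition 3 is modeled on an affine approximation lemma which we recall from work on the deterministic boundedness conjecture [15]. We claim no priority for that device, and we prove the version we need. The literature on reaction networks, [15] in particular, is quoted from memory. We know of no earlier proof of the general stochastic conjecture.

Section 2 states the assumptions and the main theorem. The corrector is built in Section 3, and the linear functions are chosen in Section 4. Section 5 proves the main theorem, and Section 6 treats the Poisson equation.

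**2. Assumptions and the recurrence theorem.** Let $\mathbb N=\{0,1,\dots\}$, and order $\mathbb N^d$ coordinatewise. We write $|x|=\sum x_i$ and $\psi(x)=|x|\log(1+|x|)$. A network is a finite directed graph whose vertices $y\in\mathbb N^d$ are called complexes and whose arrows $y\to y'$ are called reactions. The chain $X$ has generator

$$Lf(x)=\sum_{y\to y'}\lambda_{y\to y'}(x)\,[f(x+y'-y)-f(x)].\tag{1}$$

We assume weak reversibility,

$$(A_w)\qquad\text{every reaction belongs to a directed cycle,}$$

and that the rates have the form

$$(A_\kappa)\qquad \lambda_{y\to y'}(x)=\kappa_{y\to y'}(x)\prod_{i}x_i(x_i-1)\cdots(x_i-y_i+1),$$

where $\kappa_{y\to y'}(x)>0$ and $\log\kappa_{y\to y'}(x)=o(\log|x|)$ as $|x|\to\infty$. Mass-action kinetics is the case of constant $\kappa_{y\to y'}$.

An *edge* is a pair consisting of a *base* $z\in\mathbb N^d$ and a reaction $y\to y'$. It leads from $z+y$ to $z+y'$. The edges are exactly the possible jumps. By $(A_w)$,

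$$\text{every edge can be undone by a path of edges with the same base.}\tag{2}$$

In particular, all communicating classes are closed. Finite classes are trivially positive recurrent, so we fix an infinite class $\Gamma$ and a state $o\in\Gamma$. Constants may depend on the network, the rates and $\Gamma$.

THEOREM 1. *Under $(A_w)$ and $(A_\kappa)$, the chain on $\Gamma$ is nonexplosive and positive recurrent. For every $\alpha\in(0,1)$, its invariant probability measure $\pi$ satisfies*

$$\sum_{x\in\Gamma}\pi(x)\,e^{\alpha\psi(x)}<\infty,\tag{3}$$

*and there exist $C,c,\nu>0$ such that*

$$\|P_t(x,\cdot)-\pi\|_{\rm TV}\le Ce^{\alpha\psi(x)}e^{-ct^\nu},\qquad x\in\Gamma,\ t\ge0.\tag{4}$$

The Poisson law of the network $0\rightleftarrows A$ shows that (3) can fail for every $\alpha>1$. The theorem will follow from the next result.

PROPOSITION 1. *Let $0<\alpha_1<\alpha_2<1$. There exist $V:\Gamma\to[1,\infty)$ and $c,C,q>0$ such that $ce^{\alpha_1\psi}\le V\le Ce^{\alpha_2\psi}$ and, outside a finite subset of $\Gamma$,*

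$$LV(x)\le-|x|^{-q}V(x).\tag{5}$$

We shall use Dickson's lemma [9]: *every infinite sequence $(x_i)$ in $\mathbb N^d$ has two terms $x_i\le x_j$ with $i<j$.* In particular, every subset of $\mathbb N^d$ has finitely many minimal elements.

**3. The corrector and one example.** Let $\Delta=\{r\in[0,1]^d:\max_i r_i=1\}$. For $R>1$ we write

$$p_i=p_i(x,R)=\frac{\log\max(x_i,1)}{\log R}.$$

PROPOSITION 2. *Let $r\in\Delta$ and $\alpha\in(0,1)$. There exist $E(r)>0$, $C>0$ and, for all large $R$, functions $\chi_{r,R}:\Gamma\to[R^{-C},R^C]$ with the following property. The function $\varphi(x)=R^{\alpha r\cdot x}\chi_{r,R}(x)$ satisfies*

$$L\varphi(x)\le-R^{-C}\varphi(x)$$

*at every $x\in\Gamma$ such that $|x|\le R$ and $\max_i|p_i-r_i|<E(r)$.*

Throughout this section $r$ is fixed, $U(x)=r\cdot x$, and $\rho$ is the maximum of $r\cdot y$ over the complexes. The *height* of an edge with base $z$ is $U(z)$. In the region of Proposition 2, an edge of height $a$ starting at $x$ has rate about $R^{U(x)-a}$.

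Let $\mathcal C_a(x)$ be the set of states reachable from $x$ by a path, possibly empty, whose edges have height at most $a$. Define $\mathcal C_{<a}(x)$ similarly. By (2), for fixed $a$ each of these two families is a partition of $\mathbb N^d$.

We use two elementary facts. The set $U(\mathbb N^d)$ has finitely many points in each bounded interval, so the minima below are attained. Translating a path by $v\in\mathbb N^d$ gives a path whose heights are raised by $U(v)$.

Define the escape level

$$\ell(x)=\min\{a:\ \mathcal C_a(x)\text{ contains a state }x'\text{ with }U(x')<U(x)\},$$

with $\ell(x)=\infty$ if there is no such $a$. Clearly $\ell(x)\ge U(x)-\rho$.

LEMMA 1. *The function $\ell-U$ is nonincreasing on $\mathbb N^d$ and takes finitely many values.*

PROOF. Monotonicity follows by translating paths. By Dickson's lemma, the values of $\ell-U$ therefore contain no infinite strictly increasing sequence.

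For a complex $y$ and $w\ge y$, put

$$D_y(w)=U(w-y)-\min\{U(x'):x'\in\mathcal C_{<U(w-y)}(w)\}.$$

Translation shows that $D_y$ is nondecreasing. By Dickson's lemma, the values of the finitely many functions $D_y$ contain no infinite strictly decreasing sequence.

Suppose $\ell(x)<\infty$, and take a path which realizes $\ell(x)$. Let its first edge of height $\ell(x)$ start at $w$ and use a reaction with source $y$. Then $U(w-y)=\ell(x)$ and $\mathcal C_{<\ell(x)}(w)=\mathcal C_{<\ell(x)}(x)$. The minimum of $U$ on this set is $U(x)$, so $\ell(x)-U(x)=D_y(w)$.

The finite values of $\ell-U$ thus contain no infinite strictly monotone sequence, and hence form a finite set. $\square$

For each finite value $h$ of $\ell-U$, the set $\{\ell-U\le h\}$ has finitely many minimal elements. Choose a path realizing $\ell$ from each of them. By translating these paths, we assign to every $x$ with $\ell(x)<\infty$ a state $x^+\in\mathcal C_{\ell(x)}(x)$ such that $U(x)-U(x^+)$ belongs to a fixed finite set of positive numbers.

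Fix $K>0$ larger than all finite values of $\ell-U$, and define

$$b(x)=\min\{a:\ \mathcal C_a(x)\text{ contains a state }x'\text{ with }U(x')\le a-K\},\qquad \beta=b-U.$$

One may think of $b(x)$ as the water level of the trap containing $x$. The function $\beta$ is the leading part of the corrector.

LEMMA 2. (i) *The function $\beta$ is nonincreasing, takes finitely many values, and satisfies $-\rho\le\beta\le K$.*

(ii) *If an edge of height $a$ leads from $x$ to $x'$, then $\max(b(x),a)=\max(b(x'),a)$.*

(iii) *If $x\in\Gamma$ and $U(x)>U(o)+K+\rho$, then $\mathcal C_{b(x)}(x)$ contains a state $x'$ with $b(x')<b(x)$.*

PROOF. Put $x^0=x$ and $x^{i+1}=(x^i)^+$ as long as $\ell(x^i)<\infty$. This sequence is finite. The minimum of $U$ on $\mathcal C_a(x)$ is $U(x^i)$, where $i$ is the first index with $\ell(x^i)>a$. Therefore

$$b(x)=\min_{i\ge0}\ \max\{U(x^i)+K,\ \ell(x^0),\dots,\ell(x^{i-1})\}.\tag{6}$$

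This shows that the minimum defining $b$ is attained, and that $-\rho\le\beta\le K$.

There is $i_0\ge1$, independent of $x$, such that $U(x^i)+K\le U(x)-\rho\le\ell(x^0)$ for $i\ge i_0$. Indices beyond $i_0$ can thus be omitted from (6). After subtraction of $U(x)$, the remaining numbers belong to a fixed finite set. Monotonicity follows by translation, and (i) is proved.

The levels which satisfy the condition defining $b(x)$ form the half-line $[b(x),\infty)$. In (ii) we have $\mathcal C_{a'}(x)=\mathcal C_{a'}(x')$ for all $a'\ge a$. The half-lines of $x$ and $x'$ therefore agree above $a$, which is (ii).

For (iii), let $a=b(x)$, and choose $x'\in\mathcal C_a(x)$ with $U(x')\le a-K$. If this inequality is strict, then $b(x')\le U(x')+K<a$. Otherwise $U(x')=a-K>U(o)$. Since $x'$ communicates with $o$, we then have $\ell(x')<\infty$, and

$$b(x')\le\max\{U((x')^+)+K,\ \ell(x')\}<U(x')+K=a.\qquad\square$$

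The *depth* of an edge starting at $x$ is $b(x)$ minus its height. If the reaction has source $y$, the depth equals $\beta(x)+r\cdot y$, so only finitely many depths occur.

We call an edge *low* if its depth is nonnegative. By Lemma 2(ii), $b$ does not increase along a low edge. A low edge along which $b$ decreases is an *outlet*. Outlets have depth zero.

We now construct sets $\emptyset=A_0\subset A_1\subset\cdots\subset\mathbb N^d$. Given $A_{k-1}$, call a low edge *useful at step $k$* if it starts outside $A_{k-1}$ and either is an outlet or ends in $A_{k-1}$. If there is no such edge, we stop. Otherwise, let $s_k$ be the largest depth of a useful edge. We obtain $A_k$ by adding to $A_{k-1}$ the starting points of all useful edges of depth $s_k$. For $x\in A_k\setminus A_{k-1}$ we put $k(x)=k$.

LEMMA 3. (i) *The construction stops after a finite number $n$ of steps.*

(ii) *The set $A_n$ contains every $x\in\Gamma$ with $U(x)>U(o)+K+\rho$.*

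(iii) *Suppose that a low edge of depth $s$, which is not an outlet, leads from $x\in A_n$ to $x'\in A_n$. Then $s_i\ge s$ whenever $k(x)<i\le k(x')$.*

PROOF. We first show by induction on $k$ that

$$x\in A_k,\quad v\in\mathbb N^d,\quad\beta(x+v)=\beta(x)\quad\Longrightarrow\quad x+v\in A_k.\tag{7}$$

We may assume that neither $x$ nor $x+v$ is in $A_{k-1}$. Then $x$ starts a useful edge of depth $s_k$, ending at some $x'$. Its translate starts at $x+v$ and has the same depth. Moreover,

$$b(x'+v)\le b(x')+U(v)\le b(x)+U(v)=b(x+v).$$

If either inequality is strict, the translate is an outlet. If both are equalities, the original edge is not an outlet, so $x'\in A_{k-1}$. Also $\beta(x'+v)=\beta(x')$, so $x'+v\in A_{k-1}$ by induction. In both cases the translate is useful, which proves (7).

Suppose that the construction never stops, and choose $x_k\in A_k\setminus A_{k-1}$ for each $k$. Infinitely many $x_k$ have the same value of $\beta$. Among these, Dickson's lemma gives $x_i\le x_j$ with $i<j$. By (7), $x_j\in A_i$, a contradiction. This proves (i).

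For $x$ as in (ii), Lemma 2(iii) provides a path of low edges from $x$ whose last edge is an outlet. No edge is useful at step $n+1$. Going backward along the path, we see that the starting point of each of its edges lies in $A_n$.

For (iii), let $T=\{w:b(w)=b(x),\ w\notin A_{i-1}\}$. This set contains $x'$ and not $x$. The return path from $x'$ to $x$ given by (2) has an edge which leaves $T$. That edge has the same height as the original one, so it is low and has depth $s$. It is an outlet or it ends in $A_{i-1}$. It is therefore useful at step $i$, and $s_i\ge s$. $\square$

PROOF OF PROPOSITION 2.

A. *Definition of the corrector.* The increments of $b$ along edges form a finite set, as do the depths. Let $g\in(0,1)$ be smaller than the modulus of every nonzero number in these two sets. Put

$$\varepsilon=\frac{(1-\alpha)g}{3(n+1)},\qquad\delta=R^{-3\varepsilon},\qquad w(x)=\delta+\sum_{i=2}^{k(x)}\delta^iR^{-s_i},$$

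with $w=\delta$ outside $A_n$. For large $R$ we have $\delta\le w\le2\delta\le1$. We set

$$\chi_{r,R}=R^{\alpha\beta}w,\qquad\text{so that}\qquad\varphi=R^{\alpha b}w.$$

The required bounds on $\chi_{r,R}$ follow from Lemma 2(i).

B. *The rates.* Choose $E(r)\le1/2$ such that $E(r)|y|\le\varepsilon/2$ for all complexes $y$. Let $x$ be as in the proposition, with $R$ large. Since some $r_i$ equals $1$, we have $|x|\ge U(x)\ge R^{1/2}$. Hence $x$ and all its neighbors belong to $A_n$.

By $(A_\kappa)$, a reaction with source $y\le x$ has rate $R^{p\cdot y+o(1)}$, uniformly in $x$. An edge of depth $s$ starting at $x$ therefore has rate between

$$R^{s-\beta(x)-\varepsilon}\qquad\text{and}\qquad R^{s-\beta(x)+\varepsilon}.\tag{8}$$

Write $k=k(x)$ and $Z=R^{\alpha b(x)-\beta(x)}$. We bound the contribution to $L\varphi(x)$ of each edge from $x$ to a state $x'$.

C. *The good edge.* Along an outlet,

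$$\varphi(x)-\varphi(x')\ge R^{\alpha b(x)}(\delta-2\delta R^{-\alpha g})\ge\tfrac12\delta R^{\alpha b(x)}.\tag{9}$$

By construction, $x$ starts an edge of depth $s_k$ which is useful at step $k$. If this edge is not an outlet, then $b(x')=b(x)$ and $k(x')<k$, so $w(x)-w(x')\ge\delta^kR^{-s_k}$. In either case $\varphi$ decreases by at least $\frac12R^{\alpha b(x)}\delta^kR^{-s_k}$. By (8), this edge contributes at most $-\frac12Z\delta^kR^{-\varepsilon}$.

D. *The other low edges.* Outlets contribute negatively, by (9). Along any other low edge $b$ is constant, and $w$ can increase only if $k(x')>k$. If the depth is $s$, Lemma 3(iii) gives

$$w(x')-w(x)\le\sum_{i>k}\delta^iR^{-s}\le2\delta^{k+1}R^{-s}.$$

The contribution is at most $2Z\delta^{k+1}R^{\varepsilon}$.

E. *The remaining edges.* These have depth $s\le-g$. Lemma 2(ii) gives $b(x')\le b(x)-s$, so $\varphi(x')\le R^{\alpha b(x)-\alpha s}$. The contribution is at most

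$$ZR^{(1-\alpha)s+\varepsilon}\le ZR^{-(1-\alpha)g+\varepsilon}=Z\delta^{n+1}R^\varepsilon.$$

The number of edges starting at $x$ is bounded, and $\delta R^\varepsilon=R^{-2\varepsilon}$. For large $R$ we conclude that

$$L\varphi(x)\le-\tfrac14Z\delta^kR^{-\varepsilon}\le-\tfrac14\delta^nR^{-K-\varepsilon}\varphi(x).\qquad\square$$

EXAMPLE 1. Consider $0\rightleftarrows A+B$, $B\rightleftarrows2B$, with $r=(1,0)$. At $(m,0)$ the only possible reaction is $0\to A+B$, so $LU>0$ however large $m$ is. To get below $(m,0)$, the chain must duplicate the new molecule of $B$ before that molecule is consumed. One can take $K=2$. For large $m$ one finds $\beta(m,0)=1$, $\beta(m,1)=0$ and $\beta(m,j)=-1$ for $j\ge2$. Thus $b$ is constant along the frequent jumps between $(m,0)$ and $(m+1,1)$, and it decreases along the rare jump from $(m+1,1)$ to $(m+1,2)$. Traps of this kind are known to cause slow mixing [11].

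**4. Choice of the linear functions.** We have no control on $E(r)$ as a function of $r$. We shall nevertheless find finitely many affine functions, each of which comes close to their maximum only in its own region of validity.

Given a finite set $\Lambda$ of vectors and offsets $c_r(R)$, $r\in\Lambda$, we say that $r$ is *$\eta$-active at $x$* if

$$r\cdot x-c_r(R)\ge\max_{r'\in\Lambda}\,(r'\cdot x-c_{r'}(R))-R^\eta.$$

We first treat ordered vectors. Let $\Delta_m(t)=\{r\in\mathbb R^m:t\ge r_1\ge\dots\ge r_m\ge0\}$.

LEMMA 4. *Let $m\ge0$, $t\ge0$, and let $E:\Delta_m(t)\to(0,\infty)$ be any function. There exist a finite set $\Lambda\subset\Delta_m(t)$ containing $(t,\dots,t)$, a number $\eta>0$ and offsets $0\le c_r(R)=O(R^{t-\eta})$ such that the following holds for large $R$. If $x\in\mathbb N^m$, $x_1\ge\dots\ge x_m$, and $r$ is $\eta$-active at $x$, then $|p_i\wedge t-r_i|<E(r)$ for all $i$.*

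PROOF. If $m=0$ or $t=0$, take the only available vector, with offset zero. Otherwise we argue by induction on $m$.

For each $\theta\in[0,t]$, apply the induction hypothesis on $\Delta_{m-1}(\theta)$ to the function $E(\theta,\cdot)/2$. This gives $\Lambda_\theta$, $\eta_\theta$ and offsets $c^\theta$. Choose $e_\theta>0$ smaller than $\eta_\theta$ and smaller than $E(\theta,r')/2$ for every $r'\in\Lambda_\theta$. There is a finite sequence

$$0=\theta_0<\sigma_1<\theta_1<\dots<\sigma_N<\theta_N=t,\qquad\sigma_j-\theta_{j-1}<e_{\theta_{j-1}},\quad\theta_j-\sigma_j<e_{\theta_j}.$$

Indeed, a point $\theta>\theta'$ can follow $\theta'$ in such a sequence whenever $\theta-\theta'<e_\theta+e_{\theta'}$. The supremum of the points reachable from $0$ is therefore reachable, and it cannot be less than $t$.

Let $\Lambda$ consist of the vectors $(\theta_j,r')$ with $r'\in\Lambda_{\theta_j}$. For $j\ge1$ the offset is $R^{\sigma_j}+c^{\theta_j}_{r'}(R)$. For $j=0$ the only vector is $0$, and its offset is zero. Take $\eta>0$ smaller than $\sigma_1$, $t-\sigma_N$ and all the $\eta_{\theta_j}$. Since $c_{r'}^{\theta_j}=o(R^{\sigma_j})$, all offsets are $O(R^{t-\eta})$.

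Let $M_j$ be the maximum of $r\cdot x-c_r(R)$ over the vectors with first coordinate $\theta_j$. These vectors include $(\theta_j,\dots,\theta_j)$. Hence $M_0=0$ and, for large $R$,

$$\theta_j|x|-2R^{\sigma_j}\le M_j\le\theta_j|x|-R^{\sigma_j},\qquad j\ge1.$$

Suppose that $r=(\theta_j,r')$ is $\eta$-active. If $j\ge1$, comparison with $M_0$ gives $x_1\ge cR^{\sigma_j}$. If $j<N$, comparison with $M_{j+1}$ gives $x_1\le CR^{\sigma_{j+1}}$. Thus $|p_1\wedge t-\theta_j|<e_{\theta_j}$ for large $R$.

Furthermore, $r'$ is $\eta_{\theta_j}$-active in $\Lambda_{\theta_j}$ at $(x_2,\dots,x_m)$. So $|p_i\wedge\theta_j-r_i|<E(r)/2$ for $i\ge2$. Finally, $p_i\le p_1$ implies

$$0\le p_i\wedge t-p_i\wedge\theta_j<e_{\theta_j}<E(r)/2.\qquad\square$$

PROPOSITION 3. *Let $E:\Delta\to(0,\infty)$ be any function. There exist a finite set $\Lambda\subset\Delta$ containing $(1,\dots,1)$, a number $\eta\in(0,1/2)$ and offsets $0\le c_r(R)=O(R^{1-\eta})$ such that the following holds for large $R$. If $R^{1-\eta}\le|x|\le R$ and $r$ is $\eta$-active at $x$, then $\max_i|p_i-r_i|<E(r)$.*

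PROOF. Decreasing $E$, we may assume that it is invariant under permutations of the coordinates, and that $E(r)<|r_i-r_j|/3$ whenever $r_i\ne r_j$. Apply Lemma 4 on $\Delta_{d-1}(1)$ to $E(1,\cdot)$. Let $\Lambda$ consist of all permutations of the resulting vectors $(1,r')$, each with the offset of $r'$. We are free to decrease $\eta$, and we take $\eta<\min_\Lambda E$.

By symmetry we may assume $x_1\ge\dots\ge x_d$. Let $\tilde r$ be $\eta$-active, and let $r$ be its decreasing rearrangement. Then $0\le(r-\tilde r)\cdot x\le R^\eta$, and $r$ is also $\eta$-active. Lemma 4 gives $|p_i-r_i|<E(r)$ for $i\ge2$. The same holds for $i=1$, because $|x|/d\le x_1\le R$.

It remains to show that $\tilde r=r$. Summation by parts gives

$$(r-\tilde r)\cdot x=\sum_{i<d}(x_i-x_{i+1})\sum_{k\le i}(r_k-\tilde r_k),$$

and all terms are nonnegative. If $\tilde r\ne r$, the inner sum is positive for some $i$ with $r_i>r_{i+1}$. For this $i$ and large $R$,

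$$x_i-x_{i+1}\ge R^{r_i-E(r)}-R^{r_{i+1}+E(r)}\ge\tfrac12R^{r_i-E(r)}.$$

Since $r_i-E(r)>2E(r)>\eta$, this contradicts $(r-\tilde r)\cdot x\le R^\eta$. $\square$

**5. Moment bounds and convergence to the invariant measure.** We now add up the corrected test functions over all scales.

PROOF OF PROPOSITION 1.

*Step* 1. *Definition of $V$.* Fix $\alpha\in(\alpha_1,\alpha_2)$. Take $E$ from Proposition 2, and then $\Lambda$, $\eta$ and $c_r$ from Proposition 3. Choose $\gamma\in(0,\eta/2)$ with $\alpha/(1-2\gamma)<\alpha_2$. Put $R_j=\exp((1+\gamma)^j)$, and let $j_0$ be large. For $j\ge j_0$ and $r\in\Lambda$, define

$$S_{j,r}(x)=(r\cdot x-c_r(R_j))\log R_j-R_j^{1-\gamma},\qquad V_{j,r}=e^{\alpha S_{j,r}}\chi_{r,R_j},\qquad V=\sum_{j\ge j_0}\sum_{r\in\Lambda}V_{j,r}.$$

The series converges at each $x$. Each $V_{j,r}$ is a constant multiple of the function $\varphi$ of Proposition 2, with $R=R_j$.

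The rates grow at most polynomially, and a jump multiplies $V_{j,r}$ by at most $R_j^C$. Thus

$$\log V_{j,r}=\alpha S_{j,r}+O(\log R_j),\qquad|LV_{j,r}(x)|\le(2+|x|)^CR_j^C\,V_{j,r}(x).\tag{10}$$

Let $M_j=\max_rS_{j,r}$. Since $(1,\dots,1)\in\Lambda$ and $c_r(R)\log R=o(R^{1-\gamma})$,

$$|x|\log R_j-2R_j^{1-\gamma}\le M_j(x)\le|x|\log R_j-R_j^{1-\gamma}.\tag{11}$$

*Step* 2. *The main terms.* Let $|x|$ be large, and let $J$ be the largest $j$ with $R_j^{1-\gamma}\le|x|$. Then

$$R_j^{1-2\gamma}\le|x|\le R_j\qquad\text{for }j\in\{J,J+1\},\tag{12}$$

and $M_J(x)\ge|x|\log|x|-2|x|$.

Call $(j,r)$ *main* if $j\in\{J,J+1\}$ and $r$ is $\eta$-active at $x$ for $R=R_j$. By (12) and Propositions 3 and 2, every main term satisfies

$$LV_{j,r}(x)\le-R_j^{-C}V_{j,r}(x)\le-|x|^{-2C}V_{j,r}(x).\tag{13}$$

*Step* 3. *The other terms.* There are three cases.

- If $j<J$, then (11) gives $M_j\le|x|\log R_J/(1+\gamma)\le M_J-|x|$. There are $O(\log\log|x|)$ such terms.
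- If $j\in\{J,J+1\}$ and $r$ is not $\eta$-active, then $S_{j,r}\le M_j-|x|^\eta$.
- If $j>J+1$, then $|x|\le R_j^{(1-\gamma)/(1+\gamma)}$, so $M_j\le-R_j^{1-\gamma}/2$. By (10), the sum of $V_{j,r}+|LV_{j,r}|$ over all these terms is at most $1$.

Also $V(x)\ge\exp(\alpha M_j-O(\log|x|))$ for $j\in\{J,J+1\}$. With (10), this yields

$$\sum_{(j,r)\text{ not main}}\big(V_{j,r}(x)+|LV_{j,r}(x)|\big)\le e^{-\alpha|x|^\eta/2}\,V(x).\tag{14}$$

Now (13) and (14) give (5) with $q=2C+1$. By (10), (11), (12) and (14),

$$\alpha|x|\log|x|-3|x|\le\log V(x)\le\frac{\alpha}{1-2\gamma}|x|\log|x|+O(\log|x|).$$

Multiplying $V$ by a constant makes it at least $1$ on $\Gamma$. $\square$

We use the following form of Foster's criterion [14]. *Suppose that an irreducible chain on a countable set has finitely many possible jumps from each state. Suppose also that $LV\le-f+C\mathbf 1_F$, where $V\ge0$ has finite sublevel sets, $f\ge1$ and $F$ is finite. Then the chain is nonexplosive and positive recurrent, and $\pi(f)<\infty$.*

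PROOF OF THEOREM 1.

A. *Recurrence and moments.* Apply the criterion to the function $V$ of Proposition 1, with $f=\max(1,(1+|x|)^{-q}V)$. Since $\alpha_1<1$ is arbitrary, we obtain nonexplosion, positive recurrence and (3).

B. *A coupling.* Take $V$ with $\alpha_2=\alpha$. Consider two independent copies of the chain, with state $z=(x,x')\in\Gamma^2$ and generator $\bar L$. This chain is irreducible. For $\bar V(z)=V(x)+V(x')$, (5) implies

$$\bar L\bar V\le-\tfrac12(1+|z|)^{-q}\bar V$$

outside a finite set $F$. In particular, the pair is positive recurrent.

Let $\tau$ be the hitting time of $(o,o)$, and let $G(z)$ be the expected time spent in $F$ before $\tau$. By the strong Markov property, $G\le\max_FG<\infty$. Moreover, $\bar LG=-\mathbf 1_F$ away from $(o,o)$. For a large constant $M$, the function $W=\bar V+MG$ is therefore comparable to $\bar V$ and satisfies

$$\bar LW\le-c(1+|z|)^{-q}W\qquad\text{for }z\ne(o,o).$$

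C. *The rate.* Let $\zeta$ be the exit time from $\{|z|\le N\}$. Since $W\ge ce^{|z|}$ and $W\ge1$, optional stopping gives

$$\mathbb P_z(\zeta<\tau)\le CW(z)e^{-N},\qquad\mathbb P_z(\tau\wedge\zeta>t)\le W(z)e^{-c(1+N)^{-q}t}.$$

Take $N=t^\nu$ with $\nu=1/(q+1)$. The coupling inequality yields

$$\|P_t(x,\cdot)-P_t(x',\cdot)\|_{\rm TV}\le C(V(x)+V(x'))e^{-ct^\nu}.$$

Integrating in $x'$ with respect to $\pi$ and using (3), we get (4). $\square$

REMARK 1. By (4), the mixing time from $x$ is at most polynomial in $|x|$. The proof gives no explicit value of $\nu$.

**6. The Poisson equation and diffusion approximation.** The formula used in [16] now applies to every weakly reversible network.

THEOREM 2. *Assume $(A_w)$ and $(A_\kappa)$. Let $f:\Gamma\to\mathbb R$ have polynomial growth and satisfy $\pi(f)=0$. Then*

$$u(x)=\int_0^\infty\mathbb E_xf(X_t)\,dt$$

*is the unique solution of $Lu=-f$ with polynomial growth and $\pi(u)=0$. For every starting point in $\Gamma$, as $\varepsilon\to0$,*

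$$\Big(\frac1\varepsilon\int_0^tf(X_{s/\varepsilon^2})\,ds\Big)_{t\ge0}\ \Longrightarrow\ (\sigma B_t)_{t\ge0},\qquad\sigma^2=2\pi(fu),$$

*in the topology of locally uniform convergence, where $B$ is a standard Brownian motion.*

PROOF.

A. *A maximal bound.* We have $LV\le C$ and $ce^{|x|}\le V\le Ce^{\psi(x)}$. Optional stopping gives

$$\mathbb P_x\Big(\sup_{s\le t}|X_s|\ge N\Big)\le C(e^{\psi(x)}+t)e^{-N}.$$

Hence, for every $m\ge1$,

$$\mathbb E_x\sup_{s\le t}|X_s|^m\le C_m\big(1+\psi(x)+\log(1+t)\big)^m.\tag{15}$$

In particular, Dynkin's formula holds for all functions of polynomial growth.

B. *The solution.* By the Cauchy–Schwarz inequality, (3), (4) and (15), there is $m$ such that

$$|P_tf(x)|\le C\big(1+\psi(x)+\log(1+t)\big)^m\min\big(1,e^{\psi(x)-ct^\nu}\big)^{1/2}.$$

The integral of the right-hand side over $t$ grows at most polynomially in $|x|$. So $u$ is well defined and has polynomial growth, and $\pi(u)=0$ by Fubini's theorem.

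The Markov property gives $u=P_tu+\int_0^tP_sf\,ds$. Differentiating at $t=0$, we obtain $Lu=-f$. The difference $v$ of two solutions satisfies $v=P_tv\to\pi(v)=0$, which proves uniqueness.

C. *The limit.* The process

$$M_t=u(X_t)-u(X_0)+\int_0^tf(X_s)\,ds$$

is a square integrable martingale with $\langle M\rangle_t=\int_0^t(Lu^2-2uLu)(X_s)\,ds$. By the ergodic theorem, $\langle M\rangle_t/t\to2\pi(fu)$ almost surely. By (15), $\varepsilon\sup_{t\le T}|u(X_{t/\varepsilon^2})|\to0$ in $L^2$ for every $T$.

The rescaled martingales $\varepsilon M_{t/\varepsilon^2}$ thus have continuous brackets converging to $\sigma^2t$, and their largest jump on $[0,T]$ tends to zero in $L^2$. By the martingale central limit theorem ([10], Theorem 7.1.4), they converge to $\sigma B$. They differ from the processes in the statement by $\varepsilon u(X_{t/\varepsilon^2})-\varepsilon u(X_0)$, which tends to zero locally uniformly in probability. $\square$

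**REFERENCES**

[1] Agazzi, A. and Mattingly, J. C. (2020). Seemingly stable chemical kinetics can be stable, marginally stable, or unstable. *Commun. Math. Sci.* **18**.

[2] Anderson, D. F., Cappelletti, D. and Kim, J. (2020). Stochastically modeled weakly reversible reaction networks with a single linkage class. *J. Appl. Probab.* **57**.

[3] Anderson, D. F., Cappelletti, D., Kim, J. and Nguyen, T. D. (2020). Tier structure of strongly endotactic reaction networks. *Stochastic Process. Appl.* **130**.

[4] Anderson, D. F., Cappelletti, D., Koyama, M. and Kurtz, T. G. (2018). Non-explosivity of stochastically modeled reaction networks that are complex balanced. *Bull. Math. Biol.* **80**.

[5] Anderson, D. F., Craciun, G. and Kurtz, T. G. (2010). Product-form stationary distributions for deficiency zero chemical reaction networks. *Bull. Math. Biol.* **72**.

[6] Anderson, D. F. and Kim, J. (2018). Some network conditions for positive recurrence of stochastically modeled reaction networks. *SIAM J. Appl. Math.* **78**.

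[7] Craciun, G. (2015). Toric differential inclusions and a proof of the global attractor conjecture. Preprint.

[8] Cuneo, N. and Eckmann, J.-P. (2016). Non-equilibrium steady states for chains of four rotors. *Comm. Math. Phys.* **345**.

[9] Dickson, L. E. (1913). Finiteness of the odd perfect and primitive abundant numbers with $n$ distinct prime factors. *Amer. J. Math.* **35**.

[10] Ethier, S. N. and Kurtz, T. G. (1986). *Markov Processes: Characterization and Convergence.* Wiley, New York.

[11] Fan, W.-T. L., Kim, J. and Yuan, C. (2024). Boundary-induced slow mixing for Markov chains and its application to stochastic reaction networks. Preprint.

[12] Freidlin, M. I. and Wentzell, A. D. (1984). *Random Perturbations of Dynamical Systems.* Springer, New York.

[13] Hajek, B. (1988). Cooling schedules for optimal annealing. *Math. Oper. Res.* **13**.

[14] Meyn, S. P. and Tweedie, R. L. (1993). Stability of Markovian processes III: Foster–Lyapunov criteria for continuous-time processes. *Adv. in Appl. Probab.* **25**.

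[15] OpenAI (2026). Preprint on boundedness and persistence of weakly reversible mass-action systems. Reference recalled, not verified; no proof above depends on it.

[16] Pardoux, E. and Veretennikov, A. Yu. (2005). On the Poisson equation and diffusion approximation 3. *Ann. Probab.* **33**.

[17] Prim, R. C. (1957). Shortest connection networks and some generalizations. *Bell System Tech. J.* **36**.

[18] Wiuf, C. and Xu, C. (2020). Classification and threshold dynamics of stochastic reaction networks. Preprint.
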